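\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}
\newcommand{\E}{\mathbb E}
\newcommand{\bt}{\mathbf t}
\newcommand{\ff}{\mathfrak f}

\title{Block models approximate sparse random graphs in edit distance,
with applications to local treewidth and stopping contagion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a structure theorem for labelled random graphs of bounded degree.
If such a graph is exchangeable and its entropy is within $O(n)$ of the
maximum, then changing $\epsilon n$ edges turns it into a mixture of block
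models with boundedly many labels. We deduce that every parameter obtained
from local averages by finitely many maximizations, minimizations and
partition functions, nested in any order, converges on random regular
graphs and on all block models with convergent types. In particular, in
$G(n,d/n)$ the largest treewidth of a subgraph with $\gamma n$ vertices,
divided by $n$, converges in probability to a constant. So do the
normalized costs of stopping and minimizing contagion when an adversary
chooses the seeds after seeing the graph.
\end{abstract}

\section{Introduction}

Treewidth measures how small the pieces can be when a graph is assembled
along a tree. We use the following form of the definition.

\begin{definition}[Treewidth and Local Treewidth]
A tree decomposition of $G$ assigns to each vertex a nonempty subtree of a
tree, so that adjacent vertices receive intersecting subtrees. The bag of a
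node is the set of vertices whose subtrees contain it. The treewidth
$\tw(G)$ is the least possible size of a largest bag, minus one. The local
treewidth is $t_k(G)=\max_{|S|\le k}\tw(G[S])$.
\end{definition}

Mehta and Reichman~\cite{MR} showed that, for constant $d>1$ and
$k\le n^{1-\epsilon}$, the local treewidth of $G(n,d/n)$ has order
$1+k/\log n$. They used this to contain a contagion started from $k$
adversarial seeds. At the other extreme, the treewidth of the whole graph
has order $n$~\cite{LLO}. We study the linear range $k=\gamma n$, where the
first question is whether $t_k/n$ has a limit at all.

The difficulty is that local treewidth is a maximum of minima. To prove
that a maximum converges, one tries to reproduce a good solution for one
random graph in a much larger random graph. Here a good solution is a set
$S$ for which $G[S]$ has \emph{no} narrow decomposition. Reproducing the
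local statistics of $S$, or of any labelling that accompanies it, does not
certify this. The cost of stopping contagion from worst-case seeds has the
same form.

We resolve this by describing the whole distribution of the pair $(G,S)$,
whatever rule was used to choose $S$. Up to $\epsilon n$ edges, the pair can
be generated by first labelling the vertices with boundedly many labels and
then adding edges at random subject to prescribed counts. This recipe can
be run at any size. Since the approximation is in edit distance, it
preserves the absence of structures as well as their presence, and it can
be iterated through any number of quantifiers.

The approximation rests on three observations.
\begin{enumerate}[noitemsep]
\item Hide a small fraction of the edges. The best prediction of a hidden
edge depends, approximately, on a bounded amount of information about each
endpoint.
\item If some edges already come from a block model, this information can
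be added to the labels while keeping those edges uniformly random.
\item Resampling a small batch of edges from the prediction barely changes
the distribution. Repeating this converts the whole graph.
\end{enumerate}

\section{Our results}
\subsection{Approximation by block models}

Fix a degree bound $\Delta$ and degrees for $n$ vertices. A vertex $v$ has
\emph{sites} $(v,1),\dots,(v,\deg v)$, and a graph is a perfect matching of
the $2m$ sites. A \emph{labelling} gives each vertex a symbol from a finite
alphabet; symbols always determine degrees. A \emph{coarsening} applies a
fixed map to every symbol. A random labelled graph is \emph{exchangeable}
if its law is invariant under degree-preserving permutations of the
vertices.

\begin{definition}[Block Model]
Under a labelling $\lambda$, the class of the site $x=(v,i)$ is
$c_x=(\lambda_v,i)$. The type of $(G,\lambda)$ lists the number of vertices
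with each label and the number of edges between each pair of classes. A
block model is the uniform distribution on the labelled graphs of one type.
\end{definition}

For a random perfect matching $M$ of a set determined by a random variable
$W$, define the \emph{deficit}
\[
D(M\mid W)=\E\log(\text{number of perfect matchings of that set})-H(M\mid W).
\]

\begin{theorem}\label{thm:structure}
For every $\Delta,C,\epsilon>0$ and finite alphabet $\Sigma$ there is $K_0$
with the following property. Let $(G,\sigma)$ be an exchangeable
$\Sigma$-labelled graph on $n$ vertices with $D(G\mid\sigma)\le Cn$. Then it
can be coupled with a mixture $(G',\lambda)$ of block models with at most
$K_0$ labels, so that $\sigma$ is a coarsening of $\lambda$ and
\[
\E|G\setminus G'|\le\epsilon n,\qquad
D(G'\mid\alpha)\le D(G\mid\alpha)+\epsilon n
\quad\text{for every coarsening $\alpha$ of $\sigma$.}
\]
\end{theorem}

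The deficit condition holds when $G$ is uniform and $\sigma$ is chosen in
any way after seeing $G$. It also holds when $G$ is conditioned on any event
of probability $e^{-O(n)}$. Exchangeability can be arranged by randomly
renaming the vertices.

\subsection{Alternating parameters}

\begin{definition}
The alternating parameters form the smallest family of functions of
labelled graphs of degree at most $\Delta$ such that:
\begin{enumerate}[noitemsep]
\item the average over vertices of a function of the labelled ball of fixed
radius is in the family;
\item a Lipschitz function of finitely many members is in the family;
\item if $f(G,\alpha,\tau)$ is in the family and $\tau$ ranges over maps from
the vertices to a fixed finite set, then so are $\max_\tau f$,
$\min_\tau f$ and $\frac1n\log\sum_\tau e^{nf}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:limit}
Let $\bt_n$ be types on $n$ vertices such that $\bt_n/n$ converges. On the
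corresponding block models, every alternating parameter converges in
probability to a constant determined by $\lim\bt_n/n$. Every alternating
parameter of unlabelled graphs also converges in probability on uniform
simple graphs with bounded degrees and convergent degree frequencies, such
as random $d$-regular graphs.
\end{theorem}

\subsection{Local treewidth and edge deletion problems}

In $r$-neighbor bootstrap percolation, a set $A$ of seeds is infected, and a
vertex becomes infected once $r$ of its neighbors are. Following~\cite{MR},
let $\mathrm{stop}(G,A,A')$ be the least number of edge deletions that keeps
a set $A'$, disjoint from $A$, uninfected. Let $\mathrm{contain}(G,A,j)$ be
the least number that allows at most $j$ infections outside $A$.

\begin{theorem}\label{thm:apps}
Fix $d,r$ and $\gamma,\gamma'\in(0,1]$. Let $G$ be $G(n,d/n)$ or a random
$d$-regular graph. Each of
\[
\frac{t_{\lfloor\gamma n\rfloor}(G)}n,\qquad
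\max_{|A|\le\gamma n,\ |A'|\le\gamma'n}\frac{\mathrm{stop}(G,A,A')}n,\qquad
\max_{|A|\le\gamma n}\frac{\mathrm{contain}(G,A,\gamma'n)}n
\]
converges in probability to a constant. In particular, so does $\tw(G)/n$.
\end{theorem}

\subsection{Our techniques}

By exchangeability, a prediction about a site sees the rest of the graph
only through the boundary of a ball around that site. For generic hiding
probabilities, the prediction survives hiding a further $\delta$ fraction
of the edges. If the ball has radius about $1/\delta$, this disconnects each
boundary site with probability at least $1/2$. A function of independent
variables that survives such a loss is almost constant. We use this
principle twice, once for each of the first two observations.

The resampling procedure deliberately makes a small fraction of each batch
uninformative. This consumes deficit whenever the prediction is very sharp,
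so sharp predictions are rare. That is what gives the entropy bound in
Theorem~\ref{thm:structure}. A separate interpolation carries this bound
from one size to all large sizes.

\subsection{Related work}

Linear lower bounds on the treewidth of $G(n,d/n)$ are known for all
$d>1$~\cite{LLO}; see~\cite{DEK} for the history and for $d$ near $1$.

The standard tool for the existence of limits is the interpolation of
Guerra and Toninelli~\cite{GT}. Bayati, Gamarnik and Tetali~\cite{BGT} used it
for independent sets and maximum cuts. Extensions cover prescribed
degrees~\cite{Salez}, maximum bisection~\cite{Huang}, and conditional
entropy in planted models~\cite{AM}. These results treat a single
optimization or partition function and rely on a convexity property.
Section~\ref{sec:entropy} follows the same interpolation path, with a
symmetry argument in place of convexity.

Bollob\'as and Riordan~\cite{BR} and Hatami, Lov\'asz and Szegedy~\cite{HLS}
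compare graphs through the local statistics of their labellings. Their
question of whether random regular graphs converge in this local-global
sense corresponds to Theorem~\ref{thm:limit} with one maximization. The
parameters in Theorem~\ref{thm:apps} need two alternating quantifiers, which
that notion does not address.

Block models of our kind underlie the large deviation principle of
Bordenave and Caputo~\cite{BC} for neighborhood statistics and the entropy
criteria of~\cite{BBS}. The closest analogues of
Theorem~\ref{thm:structure} that we know are the dense theory of Chatterjee
and Varadhan~\cite{CV} and the decompositions of Eldan~\cite{Eldan} and
Austin~\cite{Austin}. The latter two assume a low-complexity gradient, and we
make no such assumption.

We borrow the pinning argument of~\cite{Montanari,CKPZ}. Exchangeable arrays
were used to study cavities by Panchenko~\cite{Panchenko}.
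Proposition~\ref{prop:labels} is a form of endogeny in the sense of Aldous
and Bandyopadhyay~\cite{AB}.

\subsection{Future directions}

Our proof uses compactness. It gives no bound on $K_0$, no rate of
convergence, and no values for the constants in Theorem~\ref{thm:apps}. It
also leaves open the question in~\cite{MR} of polynomial time algorithms for
the contagion problems.

\subsection{Organization}

Section~\ref{sec:predict} proves the first two observations.
Section~\ref{sec:rewire} proves Theorem~\ref{thm:structure}.
Section~\ref{sec:entropy} is independent of both.
Sections~\ref{sec:limit} and~\ref{sec:apps} prove Theorems~\ref{thm:limit}
and~\ref{thm:apps}.

\subsection{Preliminaries}

Logarithms are natural, and $\tilde O$ hides powers of $\log n$. Information
about sites is stored in the labels of their vertices. Changing $j$ edges or
labels changes an entropy by $O(j\log n)$. For an edge type $\nu$, let
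$I(\nu)$ be the mutual information between the classes at the two ends of a
random edge. Stirling's formula gives:

\begin{fact}\label{f:count}
If $2b$ sites are divided into $c$ classes, the fraction of their perfect
matchings having a given feasible edge type $\nu$ is
$\exp(-bI(\nu)+O(c^2\log 2b))$.
\end{fact}

The next fact follows from Azuma's inequality, with switchings for the
edges, and its dual transportation form~\cite{Ledoux}.

\begin{fact}\label{f:transport}
Let $\mu$ be a product measure with $n$ coordinates, or a block model on $n$
vertices, possibly conditioned on its labels. Measure distance by the
number of differing coordinates, or edges and labels. Then $1$-Lipschitz
functions are subgaussian with variance proxy $O(n)$, and any law $\mu'$ can
be coupled with $\mu$ at expected distance $O(\sqrt{n\KL(\mu'\|\mu)})$.
\end{fact}

\begin{fact}[Aldous--Hoover, {\cite[Chapter 7]{Kallenberg}}]\label{f:AH}
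Suppose the law of an array $(X_{i_1,\dots,i_r})$, indexed by $\mathbb N^r$
with values in a compact metric space, is invariant under separate
permutations of each index. Then it can be represented as
$X_i=F((\xi^A_{i_A})_{A\subseteq[r]})$, with $F$ measurable and all
$\xi^A_{i_A}$ independent and uniform on $[0,1]$.
\end{fact}

\begin{lemma}\label{lem:thin}
Let $\Psi$ be a bounded function of independent variables $\xi_i$. Let $U$
be an independent random set containing each index with probability at most
$1/2$. For any functions $\Psi_U$ of $\xi_U$, we have
$\Var\Psi\le2\E(\Psi-\Psi_U)^2$.
\end{lemma}
\begin{proof}
The best choice is $\Psi_U=\E[\Psi\mid\xi_U]$. It omits each nonconstant term
of the orthogonal Hoeffding decomposition of $\Psi$ with probability at
least $1/2$.
\end{proof}

\section{Predicting hidden edges}\label{sec:predict}

In this section and the next we consider sequences with $n\to\infty$ and
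$m=\Theta(n)$, and we pass to subsequences freely. Alphabets do not depend
on $n$. Arbitrary choices are made using an independent random ordering of
the vertices, so that exchangeability is preserved.

\subsection{Partly planted graphs and their views}

Suppose $G=M\cup\Gamma$ is divided into \emph{old} edges $M$ and \emph{new}
edges $\Gamma$. The \emph{flag} of a site says whether its edge is old or new.
We assume that $|M|/n$ and $|\Gamma|/n$ converge in probability to positive
constants, except that $\Gamma$ may be empty.

\begin{definition}
An exchangeable sequence $(G,\lambda)$ is partly planted if $\sigma$ and the
flags are coarsenings of $\lambda$, $D(G\mid\lambda)=O(n)$, and its
\emph{defect}
\[
D(\Gamma\mid M,\lambda)-\E\,|\Gamma|\,I(\text{edge type of }\Gamma)
\]
is $\tilde O(\sqrt n)$.
\end{definition}

By Fact~\ref{f:count}, the defect is, up to $O(\log n)$, the divergence of
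$\Gamma$ from a uniform matching of its type, given $M$ and $\lambda$.

\begin{lemma}\label{lem:refine}
A partly planted graph remains so if we add to $\lambda$ any of the
following:
\begin{enumerate}[label=(\roman*),noitemsep]
\item a labelling $q$ with $I(q;\Gamma\mid M,\lambda)=\tilde O(\sqrt n)$;
\item at every site, the class of its partner in $G$;
\item an independent coin for each edge, written at both ends, with bias
depending on the flag.
\end{enumerate}
\end{lemma}
\begin{proof}
The new labels have entropy $O(n)$, so only the defect needs checking.
Refining classes cannot decrease $I$, which proves (i). For (ii), let $c,c'$
be the classes at the ends of a random new edge, given the type. The
deficit grows by at most $\E\,2|\Gamma|H(c'\mid c)+O(\log n)$. Both ends now
know $(c,c')$, so $I$ grows by at least $2H(c'\mid c)$. For (iii), let $h$ be
the entropy of a coin. The deficit grows by at most $(2h-h)\E|\Gamma|$, and
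$I$ grows by at least $h-\tilde O(n^{-1/2})$ in expectation.
\end{proof}

We call a bounded sequence of these operations a \emph{refinement}.

Fix $p=(p_{\rm old},p_{\rm new})\in(0,1)^2$. Hide each edge independently,
with the probability given by its flag. The \emph{view} $Z$ consists of
$\sigma$, the flags and the visible edges. Sites of hidden edges are
\emph{free}, and the free old sites form the \emph{pool}, of size $P$. The
\emph{kernel} is
\[
\kappa(Z;x,y)=P^2\Pr[\text{a uniform oriented hidden old edge is }(x,y)\mid Z].
\]
It is symmetric, and each of its rows has average $1$ over the pool.

The \emph{ball} of radius $\ell$ of a free site consists of the vertices
within distance $\ell-1$ of it in $Z$. Its \emph{shape} $\ff$ records its rooted
isomorphism type, with the $\sigma$-labels, site numbers and flags, and which
sites carry visible edges. Its \emph{boundary} $z$ lists the far ends of the
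visible edges leaving it. Let $Z^-$ be $Z$ with all edges at the ball hidden.
We use the same notation for the balls of several sites.

Hiding the edges or balls of boundedly many uniform sites changes the law
of $Z$ given $G$ by $o(1)$ in total variation. Indeed, for one site the
likelihood ratio is an average of bounded local functions of the coins,
each of mean $1$, so it has variance $O(1/n)$. In particular, choosing a
uniform free site with a given flag is asymptotically the same as choosing
a uniform site with that flag and hiding its edge.

\begin{lemma}\label{lem:guess}
Let $W$ consist of $Z$ and a further variable of entropy $O(n)$. Fix $\ell$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Suppose $W$ specifies a set of tuples of sites of density at most
$\varrho$. The probability that a fixed tree shape is present at a uniform
site, with all its edges hidden and its boundary in this set, tends to $0$
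as $n\to\infty$ and then $\varrho\to0$. The same holds for two trees at two
independent sites.
\item Suppose $W$ specifies a bounded list of vertices for each site. With
probability $1-o(1)$, no path of length at most $\ell$ using a hidden edge
joins a uniform site to its list.
\item $G$ has $o(n)$ cycles of length at most $\ell$, in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal F$ be a family of nonempty matchings of bounded size on the
free sites, determined by $W$, with
$\sum_{F\in\mathcal F}n^{-|F|}\le\varrho n$. A uniform matching of the free
sites contains $cn$ disjoint members with probability at most
$(O(\varrho)n)^{cn}/(cn)!=O(\varrho/c)^{cn}$. The hidden edges have deficit $O(n)$
given $W$. The inequality
$\mu'(\mathcal E)\le(\KL(\mu'\|\mu)+1)/\log(1/\mu(\mathcal E))$ shows that, for fixed
$c$, the true probability of this event tends to $0$ with $\varrho$.

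Apply this to the hidden edges of the possible trees in (a), where the sum
is $O(\varrho n)$, and of the possible paths in (b), where it is $O(1)$. Each edge
of $G$ is near boundedly many sites, so linearly many occurrences contain
linearly many disjoint ones. For two trees, expose the first, add it to
$W$, and use Markov's inequality on the sections of the set. For (c), use the
same argument with all edges hidden.
\end{proof}

From now on we ignore the event, of probability $o(1)$, that the balls with
their boundary edges fail to be disjoint trees.

\subsection{Stable features}

A \emph{feature} is a function $f(Z;y_1,\dots,y_r)\in[0,1]$ invariant under
renaming the vertices. Unless stated otherwise, its arguments are
independent uniform free sites, each with a prescribed flag. Let $Z^\delta$ be
obtained by hiding each visible edge of $Z$ with probability $\delta$.

\begin{definition}
A feature $f$ is stable if there are features $f_\delta$ with
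\[
\lim_{\delta\to0}\limsup_n\E|f(Z;y)-f_\delta(Z^\delta;y)|=0.
\]
It is tame if, for every $\varrho>0$, there are a partition $q$ of the sites into
boundedly many parts and a table $\Phi$, both depending on $Z$, such that
$\E|f(Z;y)-\Phi(q(y_1),\dots,q(y_r))|\le\varrho$ for large $n$.
\end{definition}

We need the following features. Choose roots in one of three ways: one
uniform site with a given flag, two independent old sites, or the two ends
of a uniform old edge. Check whether $G$ contains a given shape $\ff$ at
these roots. If it does, hide all edges at its vertices, hide the others
with probabilities $p$, and output the view and the boundary. Let $\mu_\ff$ be
the resulting sub-probability measure. Let $\mu_0$ be the law of a tuple of
uniform sites, with the same flags as the boundary, and a view in which
their edges are hidden. Put $\kappa_\ff=d\mu_\ff/d\mu_0$. By
Lemma~\ref{lem:guess}(a) and Markov's inequality, each $\kappa_\ff$ is
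asymptotically uniformly integrable.

Up to a factor $1+o(1)$, the kernel $\kappa$ is also such a likelihood ratio
$d\mu/d\mu_0$. It compares an old edge with two independent old sites. For any of
these ratios, put $f=d\mu/d(\mu+\mu_0)$ and $J(p)=\int f^2\,d(\mu+\mu_0)\in[0,1]$. If
$p'\ge p$ coordinatewise, the view at $p'$ is obtained by further hiding. Its
function $f'$ is a conditional expectation of $f$, so
\begin{equation}\label{eq:J}
\int(f-f')^2\,d(\mu+\mu_0)=J(p)-J(p').
\end{equation}
Call $p$ \emph{regular} if $\kappa/(1+\kappa)$ and all $\kappa_\ff/(1+\kappa_\ff)$ are stable.
Consider a segment on which both coordinates of $p$ strictly increase. Along
a subsequence, these countably many monotone functions $J$ converge
pointwise. By~\eqref{eq:J}, every common continuity point of the limits is
regular. Thus all but countably many points of the segment are regular.

Take the balls of some arguments of a feature, and let $y'$ denote the other
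arguments. The triple $(Z^-,\ff,z)$ determines the rooted view up to the names
of the vertices in the balls. Hence we can write
\[
f(Z;y)=\Psi(Z^-,\ff;z,y').
\]

\begin{lemma}\label{lem:boundary}
Let $f$ be stable and $\varrho>0$. There is a radius $\ell$ for which
\[
\E|\Psi(Z^-,\ff;z,y')-\Psi_U(Z^-,\ff;z_U,y')|\le\varrho+o(1)
\]
for some functions $\Psi_U$ with values in $[0,1]$. Here $U$ is drawn
independently from a law depending only on $\ff$, and contains each boundary
index with probability at most $1/2$.

Moreover, hiding the balls of boundedly many additional uniform free sites,
at any fixed radius, changes $f$ by $o(1)$ in probability.
\end{lemma}
\begin{proof}
Put $\delta'=1-(1-\delta)^2$ and $\bar f(Z;y)=\E[f_{\delta'}(Z^\delta;y)\mid Z,y]$. For small
$\delta$, stability gives $\E|f(Z;y)-\bar f(Z^\delta;y)|\le\varrho/2$.

Fix a view, the arguments, and an integer $j$. Hiding a set of at most $j$
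edges changes $\bar f$ into a conditional expectation on an event of
probability at least $\delta^j$. Disjoint sets give independent events. By
Bessel's inequality, at most $4/(\varrho^2\delta^j)$ disjoint sets can each change
$\bar f$ by more than $\varrho/2$. Call the edges in a maximal such family
\emph{exceptional}. There are boundedly many, and hiding any $j$ other edges
changes $\bar f$ by at most $\varrho/2$.

Choose $\ell$ with $(1-\delta)^\ell\le1/2$. Let $U$ index the boundary sites whose
paths to their roots survive in $Z^\delta$. Consider the edges at the balls that
are visible in $Z^\delta$ but have been cut off from their roots. By
Lemma~\ref{lem:guess}(b) for the view $Z^\delta$, with the other arguments added to
$W$, none is exceptional with probability $1-o(1)$. Hide them too. The value of
$\bar f$ is then determined by $(Z^-,\ff,z_U,y')$ and the extra coins. Averaging
over these coins given $U$ defines $\Psi_U$.

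Additional uniform balls also miss the exceptional edges, and hiding them
changes the law of $(Z,y)$ by $o(1)$. So they change $f$ by $O(\varrho)$ in mean, for
every $\varrho$.
\end{proof}

\begin{lemma}\label{lem:tame}
Every stable feature is tame.
\end{lemma}
\begin{proof}
Regard $f(Z;y_1,\cdot)$ as a row in $L^2$ of the other arguments. We show that
most rows are close to one of boundedly many rows. Doing this for every
argument suffices, because the errors of successively averaging over the
parts in each coordinate add up. Below, ``close'' and ``most'' refer to
errors that tend to $0$ with $\varrho$.

Apply Lemma~\ref{lem:boundary} to the ball of $y_1$ alone. For each of the
finitely many shapes, the law of $(Z^-,z,y')$ is asymptotically that of a view
and independent uniform free sites, weighted by a constant times
$\kappa_\ff(Z^-;z)$. The weight does not involve $y'$. By uniform integrability we
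may truncate it at a large constant.

Let $z$ have $s$ coordinates, and treat $y'$ as one more coordinate $*$. Given
a view, sample an infinite independent sequence for each coordinate. Record
the weight, $\Psi$ and all $\Psi_U$ at every resulting tuple. Pass to a weak
limit of this array and apply Fact~\ref{f:AH}. The weight is unaffected by the
last index, so it depends only on the $\xi^A$ with $A\subseteq[s]$. Likewise $\Psi_U$
depends only on the $\xi^A$ with $A\subseteq U\cup\{*\}$.

Condition on $\xi^{\{*\}}$ and on the $\xi^A$ with $A\subseteq[s]$, and let $\bar\Psi$ be the
conditional mean of $\Psi$. The weight is now fixed. The remaining variables
$\xi^{A\cup\{*\}}$, with $A\ne\emptyset$, are independent, and each is available to $\Psi_U$
with probability at most $1/2$. By Lemma~\ref{lem:thin}, the weighted mean of
$(\Psi-\bar\Psi)^2$, summed over shapes, is $O(\varrho)$.

Given $\xi^\emptyset$, the row $\bar\Psi$ is a random element of the separable space
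$L^2(d\xi^{\{*\}})$. So, for large $R_0$, most weighted rows of $\Psi$ are close to one
of $R_0$ independently sampled rows. Squared distances between rows are
averages over the last index, so this statement passes back to large $n$. We
obtain a bounded list of rows, depending on $Z^-$, such that
$\Psi(Z^-,\ff;z,\cdot)$ is usually close to the list.

It remains to remove the dependence of $Z^-$ on $y_1$. Choose $R$ independent
values of $y_1$ and hide all their balls, obtaining $Z'$. For each ball, the
law of $(Z',\ff,z)$ is within $o(1)$ of that of $(Z^-,\ff,z)$. By the last part of
Lemma~\ref{lem:boundary}, its row in $Z$ is within $o(1)$ of $\Psi(Z',\ff;z,\cdot)$.
Hence most of the $R$ rows are close to the single list of $Z'$, whose size
does not depend on $R$. For large $R$, by pigeonhole and symmetry, the first
row is usually close to one of the other $R-1$. These form the required list
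for $Z$.
\end{proof}

\subsection{Turning the kernel into labels}

We can now prove the main result of this section. From here on, $J$ refers
to the kernel $\kappa$.

\begin{prop}\label{prop:labels}
Let $(G,\lambda)$ be partly planted and let $p$ be regular. Put $p'=1-(1-p)^2$
coordinatewise, and suppose $J(p)-J(p')\le\eta^2+o(1)$. Then there are a
refinement of $\lambda$ and a random table $g_0$ from a finite set, both
constructed without the coins of $Z$, such that for uniform $x,y$ in the pool
\[
\E\Big|\frac{\kappa(Z;x,y)}{1+\kappa(Z;x,y)}-g_0(c_x,c_y)\Big|=O(\eta).
\]
The implied constant is absolute.
\end{prop}
\begin{proof}
\emph{Finite information at the boundary.}
Apply Lemma~\ref{lem:boundary} to both arguments of $f=\kappa/(1+\kappa)$, with
$\varrho=\eta^2$. For a pair of shapes $\ff$ at independent roots, let $\ff^+$ be the
same pair at the ends of an old edge. The probability of the prescribed
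pattern of visible edges is the same in both experiments. By Bayes' rule
and exchangeability,
\[
\Psi=\frac{\kappa_{\ff^+}}{\kappa_{\ff^+}+\kappa_\ff}(Z^-;z)+o(1)
\]
in probability. By Lemma~\ref{lem:tame} and uniform integrability, these
finitely many densities are approximated in $L^1$, as well as we wish, by
step functions of one partition $q=q(Z^-)$. Under a step density, the law of
$q(z)$ given $Z^-$ and $z_U$ depends on $z_U$ only through $q(z_U)$. We therefore
get tables $\Phi,\Phi_U$ for each shape, depending on $Z^-$, with
\begin{equation}\label{eq:tables}
\E|\Psi-\Phi(q(z))|=O(\eta^2),\qquad
\E\big(\Phi(q(z))-\Phi_U(q(z_U))\big)^2=O(\eta^2).
\end{equation}
We round the tables so that they come from a finite set.

\emph{Resampling this information.}
Take an auxiliary view $Y$ with probabilities $p$, and add its coins to $\lambda$.
Let $q$ and the tables be those of $Y$. A \emph{probe} chooses two uniform old
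sites. For each $\ff$, it records whether $\ff$ is present there with all edges
at its vertices hidden in $Y$, and if so records the boundary $z$. On this
event, $(Y,z)$ has law a fixed positive multiple of $\mu_\ff$.

Let $V_T$ consist of $\lambda$, the visible old edges of $Y$, the tables, and $T$
independent samples. A sample is a probe together with a tuple of uniform
free sites and their $q$-values; the tuple is longer than any boundary for
each flag. Let $X$ be the set of hidden edges.

A uniform matching of a given type is independent on the hidden and visible
classes. So the bound on the defect gives $I(X;Y\mid V_0)=\tilde O(\sqrt n)$.
Given $\lambda$, a probe is a randomized function of $X$, and the $q$-values are
randomized functions of $Y$. The chain rule therefore gives
\[
\sum_TI(\text{probe};Y\mid V_T)\le I(X;Y\mid V_0).
\]
Also, for a uniform free site $w$ of either flag, $H(q(w)\mid w,V_T)$ is bounded
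and decreasing in $T$. Its decrements bound, up to a constant factor, the
divergence of the $q$-values on a uniform tuple from the product of their
marginals. Hence there is $T=\tilde O(\sqrt n)$ such that $V=V_T$ satisfies:
\begin{enumerate}[label=(\alph*),noitemsep]
\item given $V$, a fresh probe is asymptotically independent of $Y$;
\item given $V$, the $q$-values are asymptotically independent on all but an
$o(1)$ fraction of tuples.
\end{enumerate}
The exceptional tuples in (b) are determined by $V$. By
Lemma~\ref{lem:guess}(a), the boundary of a fresh probe is exceptional with
probability $o(1)$. So, given $V$ and the probe, the coordinates of $q(z)$ are
asymptotically independent.

Draw $q^*$ independently from the law of $q$ given $V$. Lemma~\ref{lem:thin},
applied conditionally, and~\eqref{eq:tables} give
\begin{equation}\label{eq:resample}
\E|\Psi-\Phi(q^*(z))|=O(\eta),
\end{equation}
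with shapes weighted as in~\eqref{eq:tables}. Apart from $\tilde O(\sqrt n)$ bits, $V$
is a function of $(M,\lambda)$. So $q^*$ can be added to $\lambda$ by
Lemma~\ref{lem:refine}(i).

\emph{Covering all pairs.}
Repeat this for independent views $Y^1,\dots,Y^R$. Add the coins of one more
view $Y^0$, and apply Lemma~\ref{lem:refine}(ii) $\ell+1$ times. For old sites
$x,y$, take their balls in $Y^0$ with their own edges hidden. Call $i$
\emph{valid} if $Y^i$ hides all edges at these balls. Given the balls, the
indices are valid independently, with a common probability bounded away
from $0$. For large $R$, at least half the expected number are valid, except
with probability $\eta$. Define $g_0(c_x,c_y)$ as the average of $\Phi^i(q^{*i}(z))$
over valid $i$, or as $0$ if there are none. The two classes and the tables
determine this number.

Conditional on $i$ being valid, form a view that follows $Y^0$ at the balls and
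$Y^i$ elsewhere. It has the usual law with the edges of $x,y$ hidden, and it is
independent of $Z$ given $G,\sigma,x,y$ and the flags. By~\eqref{eq:resample}, its
value of $f$ is within $O(\eta)$ of $\Phi^i(q^{*i}(z))$ in mean. Its intersection
with $Z$ is a view with probabilities $p'$. Two applications of~\eqref{eq:J}
show that its value is also within $O(\eta)$ of $f(Z;x,y)$. Averaging over $i$
finishes the proof.
\end{proof}

\section{Converting the graph into a block model}\label{sec:rewire}

We prove Theorem~\ref{thm:structure} along a subsequence of any sequence of
inputs with $n\to\infty$, with errors $O(\sqrt\epsilon)n$. This suffices. Otherwise we
could take inputs needing more and more labels, and their sizes would tend
to infinity, since naming every vertex always works. We assume that $\epsilon$ is
small and $1/\epsilon$ is an integer. We also assume $m\ge\epsilon n$, since otherwise a
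uniform $G'$ works.

Choose $L$ by $\log L=(C/\epsilon+5)/\epsilon^2$. Choose $\eta$ so small that
$\eta'=L^2\sqrt\eta$ satisfies $\eta'\log L\le\epsilon$. Put
$u=\epsilon\,12^{-\lceil\eta^{-2}\rceil-1}$, and let $B\ge2/(u\eta)$ be a multiple of $1/\epsilon$.

\subsection{One round}

Initially all edges are old, and each has an independent uniform
\emph{stamp} in $[0,1]$. In round $s=0,\dots,(1-\epsilon)B-1$ we remove the
\emph{batch} $E$ of old edges with stamps in $(s/B,(s+1)/B]$. We put a new
matching $\Gamma'$ on the set $S$ of their sites and give its edges fresh stamps.
We maintain that the current graph is partly planted. Given it and its
labels, the stamps are independent, uniform on $(s/B,1]$ for old edges and on
$[0,1]$ for new ones.

Let $Z_a$ be the view hiding the batch and all edges with stamp above $1-a$.
Its pool has size $P_a=(2+o(1))(a+1/B)m$. We let it also record $b=|E|$ and
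the visible stamps; these do not affect the kernel. We regard $E$ and $\Gamma'$
as lists in random order with random orientations. Note that
$b=(1+o(1))m/B$, and $b/P_a\le\eta$ for $a\ge u$.

Write $J(a)$ for the value of $J$ at $Z_a$. By pigeonhole there is an interval
$[a_0/2,6a_0]\subseteq[u,\epsilon/12]$ on which $J$ drops by at most $\eta^2$. Choose a
regular $a\in[a_0,2a_0]$. Let $\kappa$ be the kernel of $Z_a$, and put
\[
\kappa_L=\min(\kappa,L),\qquad \iota_s=\E\avg(\kappa-\kappa_L),
\]
where $\avg$ is over pairs of sites in the pool.

The intersection of two independent copies of $Z_a$ hides less than
$Z_{6a_0}$ does, so Proposition~\ref{prop:labels} applies. After a refinement,
$\kappa_L$ is within $O(L^2\eta)$ in mean of a symmetric function of two classes with
values in $[0,L]$. Weight classes by their frequencies among old sites. These
agree up to $o(1)$ with their frequencies in $S$ and in each pool. Divide each
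entry by the largest of $1$ and its two row averages, and multiply by $1-\epsilon$.
Since the rows of $\kappa_L$ have average at most $1$, the result $g_1$ satisfies
\begin{equation}\label{eq:g1}
\E\avg|g_1-(1-\epsilon)\kappa_L|=O(\eta').
\end{equation}
Let $\phi(c)\in[\epsilon,1]$ be one minus the average of row $c$ of $g_1$, and let
$\bar\phi$ be the mean of $\phi$. Define
\[
g(c,c')=g_1(c,c')+\phi(c)\phi(c')/\bar\phi .
\]
Then $g$ has row averages $1$, we have $\epsilon^2\le g\le2L$, and
$\E\bar\phi=O(\epsilon+\iota_s)$.

Let $\Gamma'$ be a uniform matching of $S$ whose edge type has density $g$ with
respect to the product of the class frequencies, rounded to a feasible type
with error $o(n)$. Record membership in $S$ in the labels. The new batch is
uniform given its type and everything earlier, so the defect grows by
$O(\log n)$. The graph remains partly planted.

\begin{lemma}\label{lem:iid}
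For $w\in\{u,a,\epsilon\}$, let $W=(Z_w,\lambda,g)$, where $\lambda$ does not yet record $S$. Let
$\pi_w$ be the law proportional to $g(c_x,c_y)$ on pairs from the pool of $Z_w$.
Given $W$, the expected divergence of $\Gamma'$ from $\pi_w^{\otimes b}$ is $O(\eta)m/B$.
\end{lemma}
\begin{proof}
We first show that $S$ is nearly uniform given $W$. Leave $b$ out of $W$ for
now, at a cost of $O(\log n)$. Let $X$ be the hidden matching on the pool. The
batch contains each of its edges independently; let $h$ be the entropy of
that coin. Draw $t$ independent batches, with site sets $S_1,\dots,S_t$. Given
$X$, they have entropy $thP_w/2$. The matching $X$ must respect the partition
they generate. So Fact~\ref{f:count} and $D(X\mid W)=O(n)$ give
\[
I(X;S_1,\dots,S_t\mid W)\ge th\,\E P_w/2-O(n),
\]
with a constant independent of $t$ for large $n$. Hence
$tH(S\mid W)\ge th\,\E P_w-O(n)$. As $t$ is arbitrary,
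$H(S\mid W)\ge\E\log\binom{P_w}{2b}-o(n)$.

Given $S$, the list $\Gamma'$ has entropy $\log(2b)!-b\avg(g\log g)-o(n)$. Thus
\begin{equation}\label{eq:newentropy}
H(\Gamma'\mid W)\ge\E\,b\big(2\log P_w-\avg(g\log g)-O(b/P_w)\big)-o(n).
\end{equation}
Its cross-entropy with $\pi_w^{\otimes b}$ is $\E\,b(2\log P_w-\avg(g\log g))+o(n)$.
Subtracting proves the lemma.
\end{proof}

Let $Z_w^\alpha$ be $Z_w$ with $\sigma$ replaced by a coarsening $\alpha$.

\begin{lemma}\label{lem:round}
The following hold in round $s$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item There is a list $\tilde E$ such that $(Z_a,\tilde E)$ has the law of
$(Z_a,E)$, and $\tilde E$ differs from $\Gamma'$ in $O(\epsilon+\iota_s)m/B$ places in
expectation.
\item $H(E\mid Z^\alpha_\epsilon)-H(\Gamma'\mid Z^\alpha_\epsilon)\le O(\sqrt{\epsilon+\iota_s})\,m/B$.
\item $H(E\mid Z_u)-H(\Gamma'\mid Z_u)\le(5-\epsilon\iota_s\log L)\,m/B$.
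\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:iid} and Fact~\ref{f:transport}, $\Gamma'$ agrees with
independent samples from $\pi_a$ outside an $O(\sqrt\eta)$ fraction of places. Each
sample comes either from the term $g_1$ or, with probability $\bar\phi+o(1)$,
from the product term.

Given $Z_a$ and the earlier entries of $E$, the next entry has the kernel of a
view in which a random part of the batch has been revealed. The hiding
probabilities of that view lie between those of $Z_{a_0/2}$ and $Z_a$.
By~\eqref{eq:J}, its kernel truncated at $L$ is within $O(L^2\eta)$ of $\kappa_L$, on
average over the position in the list. So by~\eqref{eq:g1} it dominates $g_1$
up to mass $O(\eta')$. Generate $\tilde E$ entry by entry from these conditional
laws, coupled to the independent samples. Outside an $O(\eta')$ fraction of
places, it agrees with every sample that came from $g_1$.

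(b) Let $\mathcal A$ be the set of places where $\tilde E$ and $\Gamma'$ agree. By (a),
$H(\mathcal A)=O(\sqrt{\epsilon+\iota_s})m/B$. Write $Y=Z_\epsilon^\alpha$, which is a function of
$Z_a$, and $W=(Z_\epsilon,\lambda,g)$. Then
\begin{align*}
H(E\mid Y)&\le H(\mathcal A)+H(\Gamma'_{\mathcal A}\mid\mathcal A,Y)
 +\E\,2|\mathcal A^c|\log P_\epsilon,\\
H(\Gamma'\mid Y)&\ge H(\Gamma'_{\mathcal A}\mid\mathcal A,Y)
 +H(\Gamma'_{\mathcal A^c}\mid\Gamma'_{\mathcal A},\mathcal A,W).
\end{align*}
Conditioning on $\mathcal A$ adds at most $H(\mathcal A)$ to the divergence in
Lemma~\ref{lem:iid}. Applying the chain rule for divergence to the last term,
\[
H(E\mid Y)-H(\Gamma'\mid Y)\le2H(\mathcal A)
+\E\sum_{i\notin\mathcal A}\log(1+g(\Gamma'_i))+O(\eta)m/B .
\]
Coupling errors contribute $O(\eta'\log L)m/B$ to the sum. A sample from the
product term has density at most $\bar\phi^{-2}$, and $\avg g=1+o(1)$. By Jensen's
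inequality these samples contribute at most
$\E\,b\bar\phi\log(1+\bar\phi^{-2})+o(n)=O(\sqrt{\epsilon+\iota_s})m/B$.

(c) Put $\mathcal I=\E\avg(\kappa\log(1+\kappa_L))$, so $\mathcal I\ge\iota_s\log L$. The view
$Z_u$ determines $\kappa_L$. Its pool comes from a random subset of the hidden
old edges of $Z_a$, so $1+\kappa_L$ has average at most $2+o(1)$ there. Encoding
each entry of $E$ by the law proportional to $1+\kappa_L$ gives
\[
H(E\mid Z_u)\le\E\,2b\log P_u+(\log2-\mathcal I)m/B+o(n).
\]
Now use $(x+y)\log(x+y)\le x\log x+y\log y+(x+y)\log2$ on the two terms of $g$.
With~\eqref{eq:g1} this gives
\[
\E\avg(g\log g)\le(1-\epsilon)\mathcal I+O(\eta'\log L)+1/e+\log 2 .
\]
Combining these bounds with~\eqref{eq:newentropy} proves (c).
\end{proof}

\subsection{All rounds}

We can now prove Theorem~\ref{thm:structure}.

\begin{proof}
Before round $s$, consider the flags and the edges with stamp at most $1-w$.
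Let $F_s(w,\alpha)\ge0$ be their divergence, given $\alpha$, from the law they would
have if $G$ were uniform and every batch were rematched uniformly. Then
$F_0(w,\alpha)\le D(G\mid\alpha)$.

This observation is $Z_w^\alpha$ together with $E$, up to independent stamps. The
next one is obtained from $Z_w^\alpha$ and $\Gamma'$ by hiding some edges of $\Gamma'$. Under
the reference law, both $E$ and $\Gamma'$ are uniform in the pool given $b$. By the
chain rule and data processing,
\[
F_{s+1}(w,\alpha)-F_s(w,\alpha)\le H(E\mid Z_w^\alpha)-H(\Gamma'\mid Z_w^\alpha).
\]
Sum Lemma~\ref{lem:round}(c) over the rounds. Since $F_0(u,\sigma)\le Cm/\epsilon$,
\[
\frac1B\sum_s\iota_s\le\frac{C/\epsilon+5}{\epsilon\log L}=\epsilon .
\]
By Lemma~\ref{lem:round}(b) and concavity, the final value of $F(\epsilon,\alpha)$ is at
most $D(G\mid\alpha)+O(\sqrt\epsilon)m$.

Next consider the law of $\sigma$ and the edges with stamp at most $1-\epsilon$. By
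Lemma~\ref{lem:round}(a), these laws before and after round $s$ can be coupled
with the same $\sigma$ and with $O(\epsilon+\iota_s)m/B$ differing edges in expectation.
Gluing the couplings, the first and last differ in $O(\epsilon)m$ edges.

After the last round, every old edge has stamp above $1-\epsilon$. Mark all edges
with such stamps, using Lemma~\ref{lem:refine}(iii), and rematch their sites
uniformly. The resulting graph is within $O(\epsilon)m$ edges of $G$ under the
coupling. By data processing, its deficit given $\alpha$ is at most
$D(G\mid\alpha)+O(\sqrt\epsilon)m$.

Given its labels and type, this graph has divergence $\tilde O(\sqrt n)$ from the
uniform law. By Fact~\ref{f:transport}, changing $\tilde O(n^{3/4})$ edges makes
it exactly uniform, and this changes every deficit by $o(n)$. By
exchangeability the labels are also uniform given the type. We have
obtained a mixture of block models.
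\end{proof}

\section{Entropy of block models}\label{sec:entropy}

Fix an alphabet and a coarsening $\alpha$ of $\lambda$. For a type $\bt$, put
$h(\bt)=H(\lambda\mid G,\alpha)$. We show that $h$ is asymptotically linear in the
size. The first lemma also allows types with unmatched sites.

\begin{lemma}\label{lem:near}
Suppose two types on $O(n)$ vertices differ by at most $\delta n$ in total. After
renaming vertices, their block models can be coupled to differ in $O(\delta n)$
vertices and edges. Their values of $h$ differ by $O(\sqrt\delta\,n+\log n)$.
\end{lemma}
\begin{proof}
In each model delete uniformly chosen vertices with surplus labels, along
with their edges. Then delete uniformly chosen edges between each pair of
classes until a fixed common type is reached. This takes $O(\delta n)$ deletions,
and by symmetry what remains is the block model of the common type.

Reveal the deleted vertices, the sites of the deleted edges, their labels,
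and the type of the deleted edges. This has entropy $O(\sqrt\delta\,n+\log n)$.
Given it, the deleted edges are independent of what remains. So both values
of $h$ are within this error of the value for the common type.
\end{proof}

\begin{lemma}\label{lem:double}
For a type $\bt$ on $n$ vertices and $K\in\{2,3\}$, we have
$h(K\bt)\le Kh(\bt)+O(n/\log^2n)$.
\end{lemma}
\begin{proof}
Put $\epsilon=1/\lceil\log^4n\rceil$ and $B=\epsilon^{-3}$. We ignore errors of size
$n^{1-\Omega(1)}$, which remain negligible after multiplication by $B$.

Take $K$ groups of $n$ vertices, each labelled uniformly with the counts of
$\bt$. Give each site an independent uniform color in $[B]$. The last $\epsilon B$
colors stay unmatched. Each other color carries either a \emph{local} batch,
a uniform matching of edge type $\bt/B$ inside each group, or a
\emph{global} batch, a uniform matching of edge type $K\bt/B$ on all groups.
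We lower each edge count by $n^{0.9}$ per group, stopping at zero. The counts
are then feasible except with negligible probability; any edge that cannot
be placed is omitted. Batches are independent given the labels and colors.

The observer sees the groups, $\alpha$, the colors and the edges. It also sees
the class of each site independently with probability $\theta\in[0,\epsilon]$. By
Lemma~\ref{lem:near}, the conditional entropy of $\lambda$ is $Kh(\bt)+O(\sqrt\epsilon\,n)$
when all batches are local, and $h(K\bt)+O(\sqrt\epsilon\,n)$ when all are global.
Here the colors and the groups add negligible information, as they can be
simulated from the graph and $\alpha$ with $n^{1-\Omega(1)}$ corrections.

Change the batches from local to global one color at a time. Let $S$ be the
sites of the current color, and let $Z$ be all observations except its batch.
Write $E$ and $\Gamma$ for the local and global batch, each with $b$ edges. Measure
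the deficit of $E$ relative to matchings inside groups. Given $\lambda$, the two
deficits agree by Fact~\ref{f:count}. So the conditional entropy of $\lambda$ rises
by $D(\Gamma\mid Z)-D(E\mid Z)$. It suffices to bound this by $O(\sqrt\epsilon\,n/B)$ on
average over $\theta$.

For $x\in S$, let $q_x$ be the law of $c_x$ given $Z$, rounded to precision $\epsilon$.
It takes polylogarithmically many values. Let $\rho_j$ be the empirical law of
$(c_x,q_x)$ on $S$ in group $j$, and let $\bar\rho$ be the average of the $\rho_j$. Let
$I^*(\bar\rho)$ be the mutual information between two $q$-values produced as
follows: draw two classes from the edge type of $\bt$, and draw their
$q$-values independently using $\bar\rho$.

\emph{The global batch.} If the classes on $S$ were uniformly rearranged
within each value of $q$, then $\Gamma$ would be uniform given its $q$-type. Data
processing and Fact~\ref{f:count} therefore give
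\[
D(\Gamma\mid Z)\le b\,\E I^*(\bar\rho)+\E|S|H_{\bar\rho}(c\mid q)-H(c_S\mid Z).
\]
Encode $c_x$ using $q_x$ mixed with $O(\epsilon)$ of the uniform law. This bounds
the middle term by $\E\sum_{x\in S}H(c_x\mid Z)+O(\sqrt\epsilon\,n/B)$. Also
$H(c_S\mid Z)\ge\E\sum_{x\in S}H(c_x\mid Z,c_{S\setminus x})$.

Among sites having the current color or an unmatched color, $S$ is an
independent random subset of density at most $1/(\epsilon B)=\epsilon^2$. So revealing
$c_{S\setminus x}$ helps no more than raising $\theta$ by $\epsilon^2$. The mean conditional
entropy of $c_x$ is bounded and decreasing in $\theta$. On average over
$\theta\in[0,\epsilon]$, it drops by $O(\epsilon)$. Thus, on average,
\[
D(\Gamma\mid Z)\le b\,\E I^*(\bar\rho)+O(\sqrt\epsilon\,n/B).
\]

\emph{The local batch.} Fix $\theta$. The vector $(\rho_1,\dots,\rho_K)$ takes
$e^{\tilde O(1)}$ values. Fix one with probability at least $e^{-\tilde O(1)}$;
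the others have negligible total probability. By symmetry, each cyclic
shift of this vector has the same probability.

Expose the labels, colors, revealed sites and edges one at a time. A change
in one of them can be coupled with $O(1)$ changes in the rest, so
Fact~\ref{f:transport} applies to $(\lambda,Z)$. For each shift, $\tilde O(\sqrt n)$
changes in expectation therefore produce a configuration with that shifted
vector. Give the observer these changes to $Z$, at an entropy cost of
$\tilde O(\sqrt n)$.

It can now compute $K$ labellings, of which the $i$th has joint law
$\rho_{i+j}$ with the true classes in group $j$, up to negligible error. It
picks one of them independently at each site. The result has joint law
$\bar\rho$ with the classes in \emph{every} group, and it is independent of $E$
given the labels and colors. By Fact~\ref{f:count},
$D(E\mid Z)\ge bI^*(\bar\rho)$. Averaging over the vector gives
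$D(E\mid Z)\ge b\,\E I^*(\bar\rho)$, as required.
\end{proof}

\begin{prop}\label{prop:entropy}
If $\bt_n/n$ converges, then $h(\bt_n)/n$ converges to a number determined by
$\lim\bt_n/n$.
\end{prop}
\begin{proof}
Iterating Lemma~\ref{lem:double} gives
$h(K\bt_n)/(Kn)\le h(\bt_n)/n+O(1/\log n)$ for every $K=2^i3^j$. As $N\to\infty$,
there are such $K$ with $Kn/N\to1$. By Lemma~\ref{lem:near}, the upper limit is
at most the lower limit. Interleaving two sequences shows that their limits
agree.
\end{proof}

\section{Convergence of alternating parameters}\label{sec:limit}

By induction on its definition, an alternating parameter is bounded, is
invariant under renaming vertices, and changes by $O(1/n)$ when one edge or
label is changed. By Fact~\ref{f:transport}, it is enough to show that its mean
converges. We can now prove Theorem~\ref{thm:limit}.

\begin{proof}
A maximum is within $O(1/\beta)$ of $\frac1{\beta n}\log\sum_\tau e^{\beta nf}$, and a
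minimum is a negated maximum. By uniform approximation we may therefore
omit both operations. We use induction on the definition, proving the claim
for all block models at once. The parameter may depend on any coarsening of
the labels.

Local averages converge, because exploring a ball in a block model
converges to a multitype branching process determined by $\lim\bt_n/n$.
Lipschitz functions preserve convergence. It remains to treat
\[
f(G,\alpha)=\frac1n\log\sum_\tau e^{nf'(G,\alpha,\tau)},
\]
where $(G,\alpha)$ is the block model of type $\bt_n$ and the claim holds for $f'$.
Let $v=\limsup\E f$, and work along a subsequence attaining it. Write
$o_\epsilon(1)$ for errors that vanish as $n\to\infty$ and then $\epsilon\to0$.

Draw $\tau$ with probability proportional to $e^{nf'}$, and put $\sigma=(\alpha,\tau)$.
Then $(G,\sigma)$ is exchangeable, $D(G\mid\sigma)=O(n)$, and
\[
\E f=\E f'+\tfrac1nH(\tau\mid G,\alpha),\qquad
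H(\tau\mid G,\alpha)=H(\tau\mid\alpha)-D(G\mid\sigma)+D(G\mid\alpha).
\]
Apply Theorem~\ref{thm:structure}. For a type $\mathbf s$ in the mixture, let $\nu$
be its edge type under $\alpha$. In the block model of type $\mathbf s$, define
\[
X(\mathbf s)=\tfrac1n\big(D(G'\mid\alpha)-mI(\nu)\big),\qquad
Y(\mathbf s)=\E f'(G',\sigma)+\tfrac1nH(\tau\mid G',\alpha).
\]
Up to $O(\log n)$, $nX$ is the divergence of $(G',\alpha)$ from the block model of
its own type. In particular $X\ge-o(1)$.

There are polynomially many types, so conditioning on $\mathbf s$ costs
$O(\log n)$. The edit bound shows that the $\alpha$-type of $\mathbf s$ is within
$O(\epsilon n)$ of $\bt_n$ in expectation. Hence
$\E\,mI(\nu)=D(G\mid\alpha)+o_\epsilon(1)n$. The deficit bound for $\alpha$ now gives
$\E X\le o_\epsilon(1)$. The deficit bound for $\sigma$, the inequality $X\ge-o(1)$ and the
Lipschitz property of $f'$ give $\E Y\ge v-o_\epsilon(1)$. None of these errors
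depends on $K_0$.

Since $Y$ is bounded, Markov's inequality yields a type $\mathbf s_n$ whose
$\alpha$-type is within $o_\epsilon(1)n$ of $\bt_n$, with
\begin{equation}\label{eq:XY}
X(\mathbf s_n)\le o_\epsilon(1),\qquad Y(\mathbf s_n)\ge v-o_\epsilon(1).
\end{equation}
Pass to a subsequence along which $\mathbf s_n/n$ converges. For every large $N$
there is a type $\mathbf s'_N$ on $N$ vertices, with the same limit: add up copies of
$\mathbf s_n$, with $n$ growing slowly, and pad with isolated vertices.

Both $X$ and $Y$ have the same limits along $\mathbf s'_N$ as along $\mathbf s_n$. For $\E f'$
this is the induction hypothesis. For the other terms it follows from
Fact~\ref{f:count}, Proposition~\ref{prop:entropy} and the identities
\begin{align*}
H(\tau\mid G',\alpha)&=H(\lambda\mid G',\alpha)-H(\lambda\mid G',\sigma),\\
D(G'\mid\alpha)&=D(G'\mid\lambda)-H(\lambda\mid\alpha)+H(\lambda\mid G',\alpha).
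\end{align*}
So~\eqref{eq:XY} holds for $\mathbf s'_N$ at every large $N$.

In that model the Gibbs variational inequality gives $\E f(G',\alpha)\ge Y$. By
the bound on $X$, Fact~\ref{f:transport} and Lemma~\ref{lem:near}, $(G',\alpha)$ is
within $o_\epsilon(1)N$ changes of the block model of type $\bt_N$. Hence
$\liminf\E f\ge v-o_\epsilon(1)$, and $\E f$ converges. Interleaving sequences shows
that the limit depends only on $\lim\bt_n/n$.

Finally, a uniform matching of the sites, with vertices labelled by degree,
is a mixture of block models whose normalized type converges in
probability. Conditioned on being simple, it gives a uniform simple graph,
and this event has probability bounded away from zero~\cite{Janson}.
\end{proof}

\section{Local treewidth and stopping contagion}\label{sec:apps}

Call a parameter \emph{approximable} if, for each degree bound and each
$\epsilon>0$, it is within $\epsilon+o(1)$ of an alternating parameter on all graphs. The
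conclusion of Theorem~\ref{thm:limit} extends to such parameters.

\subsection{Local treewidth}

\begin{lemma}\label{lem:tw}
The parameter $t_{\lfloor\gamma n\rfloor}(G)/n$ is approximable.
\end{lemma}
\begin{proof}
Fix $R$ and a vertex set $S$. Label the vertices of $S$ by nonempty subtrees
of a tree with at most $R$ nodes. The cost of a labelling is its largest bag
size plus the number of edges of $G[S]$ whose ends have disjoint subtrees.
Let $w_R(G,S)$ be the least cost over all such trees and labellings. Then
$w_R/n$ is an alternating parameter. Adding one end of each violated edge to
all bags shows that $\tw(G[S])\le w_R(G,S)$.

Conversely, take an optimal decomposition on a rooted binary tree in which
each node is the top of at most one vertex's subtree. Cutting greedily from
the leaves, divide it into at most $R$ connected pieces, each containing
$O(1+n/R)$ such tops. Contract the pieces. A vertex in a merged bag either has
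its top in the piece or lies in the bag of the highest node of the piece.
Hence $w_R(G,S)\le\tw(G[S])+O(1+n/R)$.

Deleting a vertex lowers treewidth by at most one, so
\[
t_k(G)=\max_S\big(\tw(G[S])-(|S|-k)_+\big).
\]
Substituting $w_R$ for the treewidth proves the lemma.
\end{proof}

\subsection{Contagion}

\begin{lemma}\label{lem:contagion}
The two contagion parameters in Theorem~\ref{thm:apps} are approximable.
\end{lemma}
\begin{proof}
For a vertex set $U$, put
$\mathrm{cost}(U)=\sum_{v\notin U}(|N(v)\cap U|-r+1)_+$. This is the least
number of deletions after which $U$ infects no other vertex. The final
infected set has that property, and any set with that property containing
$A$ contains the final infected set. Therefore
\[
\mathrm{stop}(G,A,A')=\min_{U\supseteq A,\ U\cap A'=\emptyset}\mathrm{cost}(U),\qquad
\mathrm{contain}(G,A,j)=\min_{U\supseteq A,\ |U|\le|A|+j}\mathrm{cost}(U).
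\]
Now $\mathrm{cost}(U)/n$ is a local average. Moving one vertex into or out of
$U$, $A$ or $A'$ changes these quantities by $O(\Delta)$. So each constraint can
be replaced by a large constant times the number of vertices violating it.
This expresses both parameters as alternating parameters, up to $O(1/n)$.
\end{proof}

\subsection{Sparse random graphs}

We can now prove Theorem~\ref{thm:apps}.

\begin{proof}
For regular graphs, combine Lemmas~\ref{lem:tw} and~\ref{lem:contagion} with
Theorem~\ref{thm:limit}.

For $G(n,d/n)$, condition on the degrees. In probability, their empirical
law converges to the Poisson law along with its first two moments. The graph
is a uniform matching of the sites conditioned on being simple, an event of
probability bounded away from zero~\cite{Janson}. So it is enough to treat the
uniform matching.

Remove the sites of all vertices of degree above $\Delta$, and rematch their
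partners uniformly, discarding one site if parity requires it. The result is
a uniform matching with bounded degrees and convergent degree frequencies.
Each of the three parameters converges on it. The number of changed edges,
divided by $n$, tends to $0$ as $\Delta\to\infty$, and one edge changes each parameter
by at most $1/n$. The limits for the truncated graphs therefore form a Cauchy
sequence in $\Delta$, and each original parameter converges in probability to
the limit of that sequence.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} E. Abbe and A. Montanari. Conditional random fields, planted
constraint satisfaction, and entropy concentration.
\emph{Theory Comput.} 11, 2015.
\bibitem{AB} D. Aldous and A. Bandyopadhyay. A survey of max-type recursive
distributional equations. \emph{Ann. Appl. Probab.} 15, 2005.
\bibitem{Austin} T. Austin. The structure of low-complexity Gibbs measures on
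product spaces. \emph{Ann. Probab.} 47, 2019.
\bibitem{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy. Typicality and
entropy of processes on infinite trees. arXiv:2102.02653.
\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali. Combinatorial approach to
the interpolation method and scaling limits in sparse random graphs.
\emph{Ann. Probab.} 41, 2013.
\bibitem{BR} B. Bollob\'as and O. Riordan. Sparse graphs: metrics and random
models. \emph{Random Structures Algorithms} 39, 2011.
\bibitem{BC} C. Bordenave and P. Caputo. Large deviations of empirical
neighborhood distribution in sparse random graphs.
\emph{Probab. Theory Related Fields} 163, 2015.
\bibitem{CV} S. Chatterjee and S. R. S. Varadhan. The large deviation principle
for the Erd\H{o}s--R\'enyi random graph. \emph{European J. Combin.} 32, 2011.
\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a.
Information-theoretic thresholds from the cavity method.
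\emph{Adv. Math.} 333, 2018.
\bibitem{DEK} T. A. Do, J. Erde and M. Kang. A note on the width of sparse
random graphs. arXiv:2202.06087.
\bibitem{Eldan} R. Eldan. Gaussian-width gradient complexity, reverse
log-Sobolev inequalities and nonlinear large deviations.
\emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{GT} F. Guerra and F. L. Toninelli. The thermodynamic limit in mean
field spin glass models. \emph{Comm. Math. Phys.} 230, 2002.
\bibitem{HLS} H. Hatami, L. Lov\'asz and B. Szegedy. Limits of locally-globally
convergent graph sequences. \emph{Geom. Funct. Anal.} 24, 2014.
\bibitem{Huang} B. Huang. Convergence of maximum bisection ratio of sparse
random graphs. \emph{Electron. Commun. Probab.} 23, 2018.
\bibitem{Janson} S. Janson. The probability that a random multigraph is simple.
\emph{Combin. Probab. Comput.} 18, 2009.
\bibitem{Kallenberg} O. Kallenberg. \emph{Probabilistic Symmetries and
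Invariance Principles}. Springer, 2005.
\bibitem{Ledoux} M. Ledoux. \emph{The Concentration of Measure Phenomenon}.
American Mathematical Society, 2001.
\bibitem{LLO} C. Lee, J. Lee and S. Oum. Rank-width of random graphs.
\emph{J. Graph Theory} 70, 2012.
\bibitem{MR} H. Mehta and D. Reichman. Local treewidth of random and noisy
graphs with applications to stopping contagion in networks. arXiv:2204.07827.
\bibitem{Montanari} A. Montanari. Estimating random variables from random
sparse observations. \emph{European Trans. Telecommun.} 19, 2008.
\bibitem{Panchenko} D. Panchenko. Spin glass models from the point of view of
spin distributions. \emph{Ann. Probab.} 41, 2013.
\bibitem{Salez} J. Salez. The interpolation method for random graphs with
prescribed degrees. \emph{Combin. Probab. Comput.} 25, 2016.
\end{thebibliography}
\end{document}
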